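# A Clifford model for the cohomology ring of every compact connected Lie group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give one formula for the cohomology ring $H^*(G;R)$, valid for every compact connected Lie group or Kac–Moody group $G$ and every commutative ring $R$. The ring is the cohomology of an explicit differential Clifford algebra built from the Schubert calculus of $G/T$. It follows that the spectral sequence of $G\to G/T$ always degenerates at $E_3$, that $H^*(G;R)\cong E_3$ additively, and that this holds multiplicatively when $2$ is invertible in $R$. The proof does not use the classification of Lie groups.

## 1. Introduction

Cohomology is integral unless coefficients are shown, and $R$ is any commutative ring.

Let $G$ be a compact connected Lie group with maximal torus $T$. The Serre spectral sequence of $G\to G/T$ has
$$E_3(G;R)=\operatorname{Tor}^{H^*(BT)}(H^*(G/T),R).$$
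Duan and Zhao [DZ, Problem 1.1] ask for a construction of the ring $H^*(G;R)$ that is free of the type of $G$. They also record the conjectures of Kac [K1, K2] and Marlin that, over $\mathbb Z$, one has $E_3=E_\infty$ and $E_3\cong H^*(G)$.

### Previous results

* **Field coefficients.** Degeneration at $E_3$ is due to Leray in characteristic $0$ and to Kac [K1] in characteristic $p$. For Kac–Moody groups see [K2, Ki].
* **Simply connected groups.** Pittie [P] computed the integral ring of $Spin(n)$, and also that of $SO(n)$. Duan and Zhao [DZ] (see also [D1]) proved both conjectures, additively, for simply connected $G$. They also computed the rings of the five exceptional groups. Their proof uses tables of data for each simple type, and the squares of the odd generators are found group by group.
* **Other groups.** Duan [D2, D3] gave a recursive procedure based on Gysin sequences, and carried it out for $PU(n)$, $PSp(n)$, $PE_6$ and $PE_7$. Duan and Wu [DW] describe $H^*(G)$ modulo torsion for all compact connected $G$.
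* **Homogeneous spaces.** Franz [F1], refining the additive theorem of Munkholm [Mu], determined the ring $H^*(G/L;R)$ over a principal ideal domain in which $2$ and the torsion primes of both $G$ and $L$ are invertible.

I know of no earlier formula for the integral ring of an arbitrary compact connected group. Nor do I know of a proof of the integral conjectures in that generality, or for general Kac–Moody groups. All of these follow from the construction below.

### The construction

An *even space* is a space homotopy equivalent to a connected CW complex with only even-dimensional cells, finitely many in each dimension. Any simply connected CW complex whose homology is free, even and of finite type is an even space.

A *polynomial ring* has generators of positive even degree, finitely many in each degree. A graded algebra over a field is a *complete intersection* if it is a polynomial ring modulo a homogeneous regular sequence. A degreewise finitely generated free graded ring $A$ is a complete intersection if every $A\otimes\mathbb F_p$ is one.

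Let $X\to B$ be a map of even spaces, with homotopy fibre $Y$. Assume that $S=H^*(B)$ is a polynomial ring on generators $x$, and that $A=H^*(X)$ is a complete intersection. All choices below are homogeneous.

1. Choose generators $y$ of the $S$-algebra $A$, finitely many in each degree. Write $A=Q/I$ with $Q=S[y]$. Let $r_1,r_2,\dots\in I$ lift a basis of $I/Q^+I$, which is a free abelian group by Lemma 1.
2. For each variable $z$ of $Q$, choose $s_z\in Q$ representing $Sq^{|z|-2}z\in A/2$. For a variable $x$ of $S$, take $s_x\in S$ representing $Sq^{|x|-2}x\in S/2$. When $|z|=2$ one may take $s_z=z$.
3. Put
$$\beta_{ij}=\sum_z s_z\,\frac{\partial r_i}{\partial z}\,\frac{\partial r_j}{\partial z}.$$
We shall show that $\beta_{ii}$ is divisible by $2$ in $A$. Choose $\gamma_i\in Q$ with $2\gamma_i\equiv\beta_{ii}\pmod I$.
4. Let a bar denote reduction to $P=Q/S^+Q=\mathbb Z[y]$. Define a differential graded $P$-algebra, with $|e_i|=|r_i|-1$, by
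$$\mathcal C=P\langle e_1,e_2,\dots\rangle\big/\big(e_i^2=\bar\gamma_i,\ \ e_ie_j+e_je_i=\bar\beta_{ij}\ \ (i\ne j)\big),\qquad de_i=\bar r_i .$$

**Theorem A.** *For any such choices:*

1. *There is an isomorphism of graded $P\otimes R$-algebras $H^*(Y;R)\cong H^*(\mathcal C\otimes R)$, natural in $R$.*
2. *$H^*(Y;R)\cong\operatorname{Tor}^S(A,R)$ as graded $A\otimes R$-modules.*
3. *If $2$ is invertible in $R$, then $H^*(Y;R)\cong\operatorname{Tor}^S(A,R)$ as graded algebras.*

By a Kac–Moody group we mean the simply connected unitary form attached to a generalized Cartan matrix [K2], with its standard torus $T$.

**Theorem B.** *Let $G$ be any compact connected Lie group or Kac–Moody group. Theorem A applies to $G/T\to BT$, whose fibre is $G$. For every $R$:*

1. *$H^*(G;R)\cong H^*(\mathcal C\otimes R)$ as rings.*
2. *$E_3(G;R)=E_\infty(G;R)$, and $H^*(G;R)\cong E_3(G;R)$ as $H^*(G/T;R)$-modules.*
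3. *If $2$ is invertible in $R$, then $H^*(G;R)\cong E_3(G;R)$ as rings.*

The map $H^*(BT)\to H^*(G/T)$, the products of Schubert classes and their Steenrod squares are given by uniform formulas in the root datum [Ku, DZ2]. So (1) answers the problem of Duan and Zhao for all groups and all coefficients.

Statement (3) needs no hypothesis on the odd torsion of $G$. Its hypothesis on $2$ cannot be dropped: odd classes square to zero in $E_3$, but not in $H^*(G_2)$ or $H^*(SO(3);\mathbb F_2)$.

**Theorem C.** *Let $G$ be any compact connected Lie group, and let $L$ be a closed connected subgroup with $H^*(L)$ torsion-free. Theorem A applies to $EL\times_L(G/T)\to BT$, and so computes the ring $H^*(G/L;R)$ for every $R$.*

Here neither $2$ nor the torsion primes of $G$ need be inverted.

### Ideas taken from elsewhere

The structure of $H^*(G/T;\mathbb F_p)$ used in §2 is due to Kac, Peterson and Kitchloo [K1, K2, Ki]. Section 3 adapts the description of products on regular quotients by quadratic forms, due to Strickland [S] and Jeanneret–Wüthrich [JW]. Even $E_2$-cell structures on polynomial algebras go back to Lurie and Hahn–Wilson; see [ABM] and [W, Appendix B]. Franz [F2] used $E_2$-structures to find a twisted Koszul product for toric varieties.

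The main new step is the computation of the quadratic form in Propositions 7 and 9.

## 2. Complete intersections

Write $h$ for Hilbert series. Over a field, homogeneous elements $r_i\in Q^+$, finitely many in each degree, form a regular sequence if and only if
$$h_{Q/(r_1,r_2,\dots)}=h_Q\prod_i(1-t^{|r_i|}).\tag{2.1}$$
Indeed, the series $h_{Q/(r_1,\dots,r_n)}/\prod_{i\le n}(1-t^{|r_i|})$ increases coefficientwise with $n$. It is unchanged at step $n$ exactly when $r_n$ is a non-zero-divisor.

Let $K(\mathbf r)=Q\otimes\Lambda(e_1,e_2,\dots)$, with $de_i=r_i$, be the Koszul algebra.

**Lemma 1.** *Let $A$ be a complete intersection over $\mathbb Z$. Let $Q\to A$ be any surjection from a polynomial ring, with kernel $I$. Then $I/Q^+I$ is free. If $\mathbf r$ lifts a basis of it, then $K(\mathbf r)\to A$ is a quasi-isomorphism.*

*Proof.* Over a field, put $m_d=\dim(I/Q^+I)^d$. The series $h_Q\prod_d(1-t^d)^{m_d}$ does not depend on the presentation. This is because minimal presentations are isomorphic, and any other arises from a minimal one, after a change of variables, by adjoining variables that map to zero. By (2.1), minimal relations therefore form a regular sequence in every presentation of a complete intersection.

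Now work over $\mathbb Z$. Since $A$ is free, $I\otimes\mathbb F_p$ is the kernel of $Q\otimes\mathbb F_p\to A\otimes\mathbb F_p$. So the numbers $m_d(p)=\dim (I/Q^+I)^d\otimes\mathbb F_p$ satisfy
$$\prod_d(1-t^d)^{m_d(p)}=h_A/h_Q.$$
They are thus independent of $p$, and $I/Q^+I$ is free.

The cone of $K(\mathbf r)\to A$ is degreewise finitely generated and free, and is acyclic modulo every prime. Hence it is acyclic. ∎

**Lemma 2.** *Over a field, suppose that $A$ is free over a graded subalgebra $A'$. If $A'$ and $A''=A/A'^+A$ are complete intersections, so is $A$.*

*Proof.* Write $A'=Q'/(\mathbf r')$ and $A''=Q''/(\mathbf r'')$ with regular sequences. Lifting generators gives a surjection $Q=Q'\otimes Q''\to A$. Alter each $r''_i$ by an element of $Q'^+Q$ to get an element $\tilde r_i''$ of the kernel.

The surjection $Q/(\mathbf r',\tilde{\mathbf r}'')\to A$ of $A'$-modules is bijective modulo $A'^+$. Its target is free, so it is bijective. Since $h_A=h_{A'}h_{A''}$, criterion (2.1) applies. ∎

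**Proposition 3.** *For $G$ as in Theorem B, the ring $H^*(G/T)$ is a complete intersection.*

*Proof.* In this proof coefficients are $\mathbb F_p$. Let $c:S=H^*(BT)\to A=H^*(G/T)$ be the characteristic map, and let $J$ be its kernel.

We use the following standard facts [Ku, Chapter XI]. The simple reflections $w_i$ and the divided differences $\Delta_i$ act on $S$ and $A$ and commute with $c$. They satisfy
$$\Delta_i(ab)=\Delta_i(a)b+w_i(a)\Delta_i(b).$$
A positive-degree element of $A$ killed by all $\Delta_i$ is zero, as one sees from their action on the Schubert basis.

*Step 1: $A$ is free over $S/J$, and $S/J$ is a complete intersection.* Let $N$ be either of the $S$-modules $A$ and $J$. Choose minimal homogeneous generators $n_\alpha$. Let $F\subset S^+$ be the ideal generated by the coefficients of all relations $\sum f_\alpha n_\alpha=0$.

Minimal free covers are isomorphic, so $F$ does not depend on the generators. Hence $w_iF=F$. Applying $\Delta_i$ to a relation gives
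$$\sum\Delta_i(f_\alpha)n_\alpha+\sum w_i(f_\alpha)\Delta_i(n_\alpha)=0.$$
Expanding $\Delta_i(n_\alpha)$ in the generators shows that $\Delta_i(f_\alpha)\in F$. Thus $\Delta_iF\subset F$, and induction on degree gives $c(F)=0$.

So $F\subset J$, which says that $N/JN$ is free over $S/J$. For $N=A$ this is the first assertion. For $N=J$ it says that $J/J^2$ is free over $S/J$. By the Ferrand–Vasconcelos theorem [BH, Theorem 2.2.8], an ideal of finite projective dimension with this property is generated by a regular sequence.

*Step 2: $\bar A=A/S^+A$ is a complete intersection.* Consider the bundle $Z=G\times_T(G/T)\to G/T$. It is pulled back from $ET\times_T(G/T)\to BT$, and $H_T^*(G/T)/(S^+)=A$. By Leray–Hirsch, the quotient of $H^*(Z)$ by the ideal generated by the classes $c(S^+)$ from the base is the algebra $\bar A\otimes A$.

The multiplication $Z\to G/T$, $[g,hT]\mapsto ghT$, therefore induces an algebra map $\psi:A\to\bar A\otimes A$. Restrict to the fibre $[1,hT]$ and to the section $[g,T]$. For $a\in A^+$ this gives
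$$\psi(a)\equiv\bar a\otimes1+1\otimes a\pmod{\bar A^+\otimes A^+}.$$
In degree $2$ this is an equality, so $\psi$ descends to a counital coproduct on $\bar A$.

By the Hopf–Borel theorem [MM, §7], which does not need coassociativity, $\bar A$ is a tensor product of algebras on one generator. So it is a complete intersection. Lemma 2 finishes the proof. ∎

## 3. Monoids and Clifford algebras

Let $Q$ be a polynomial ring over $\mathbb Z$. Let $D(Q)$ be the derived category of dg $Q$-modules, with its derived tensor product.

Let $(M,\mu)$ be an associative unital monoid in $D(Q)$ whose cohomology ring $A$ is commutative and concentrated in even degrees. Put $I=\ker(Q\to A)$. We do not yet assume that $Q\to A$ is onto.

### The quadratic form

For any finite list $\mathbf r=(r_1,\dots,r_n)$ of homogeneous elements of $I$, consider the graded ring
$$\mathcal H(\mathbf r)=H^*(M\otimes K(\mathbf r)).$$
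The contractions $\iota_i=\partial/\partial e_i$ induce odd derivations of this ring that vanish on $A$.

For a single $r\in I$ there is an exact sequence
$$0\to A\to\mathcal H(r)\xrightarrow{\ \iota\ }A\to0.$$
So the even part of $\mathcal H(r)$ is $A$, and $\iota$ maps the odd part bijectively to $A$. Let $\xi_r$ be the odd class with $\iota\xi_r=1$. It commutes with $A$, because $\iota$ kills the commutator.

Let $\xi_i\in\mathcal H(\mathbf r)$ be the image of $\xi_{r_i}$. The ordered square-free monomials in the $\xi_i$ form an $A$-basis of $\mathcal H(\mathbf r)$. This follows by induction, because multiplication by $\xi_n$ splits the long exact sequence
$$\cdots\to\mathcal H(r_1,\dots,r_{n-1})\to\mathcal H(\mathbf r)\xrightarrow{\ \iota_n\ }\mathcal H(r_1,\dots,r_{n-1})\to\cdots.\tag{3.1}$$
In particular, the common kernel of the $\iota_i$ is $A$. Working in $\mathcal H(r)$ and $\mathcal H(r,r')$, we can therefore define
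$$q(r)=\xi_r^2\in A,\qquad b(r,r')=\xi_r\xi_{r'}+\xi_{r'}\xi_r\in A .$$

Suppose that $r=\sum c_ir_i$. The dga map $K(r)\to K(\mathbf r)$, $e\mapsto\sum c_ie_i$, sends $\xi_r$ to $\sum c_i\xi_i$, since both classes are odd and have the same contractions. Applying this to two elements at once shows that
$$b\text{ is symmetric and }Q\text{-bilinear},\qquad b(r,r)=2q(r),\qquad b(I^2,I)=0.\tag{3.2}$$
By construction, $q$ and $b$ are natural for maps of monoids and for restriction of scalars along ring maps $Q'\to Q$.

### The form determines the monoid

The Clifford algebra of a quadratic form on a free module with basis $e_i$ is free on the ordered square-free monomials. Every linear form $\ell$ extends to an odd derivation $\iota_\ell$. On ordered monomials, $\iota_\ell$ is given by the same formula as in the exterior algebra. These derivations anticommute and square to zero.

Thus $de_i=r_i$ makes a Clifford algebra into a dga whose underlying complex is $K(\mathbf r)$.

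**Proposition 4.** *Suppose that $A=Q/I$ and that $K(\mathbf r)\to A$ is a quasi-isomorphism, where $\mathbf r$ may be infinite. Choose lifts $\tilde q_i,\tilde b_{ij}\in Q$ of $q(r_i)$ and $b(r_i,r_j)$. Let $\widetilde{\mathcal C}$ be the Clifford dga over $Q$ with*
$$e_i^2=\tilde q_i,\qquad e_ie_j+e_je_i=\tilde b_{ij}\quad(i<j),\qquad de_i=r_i.$$
*Then $\widetilde{\mathcal C}\cong M$ as monoids in $D(Q)$.*

*Proof.* First consider finite lists. A morphism $u:K(\mathbf r)\to M$ induces, through $\mu(1\otimes u)$, an $A$-linear map $u^\sharp:\mathcal H(\mathbf r)\to A$. The resulting map
$$[K(\mathbf r),M]^*\longrightarrow\operatorname{Hom}^*_A(\mathcal H(\mathbf r),A)\tag{3.3}$$
is bijective. This is clear for the empty list. It follows in general from the five lemma and the split sequence (3.1).

For $r\in I$, the unit $Q\to M$ extends uniquely to a morphism $\phi_r:K(r)\to M$. Write $u\cdot v=\mu(u\otimes v)$.

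On $K(r)\otimes K(r')$, with generators $e,e'$, let $\tau$ be the symmetry. Let $\theta$ be the chain map to $Q$ that takes the coefficient of $e\otimes e'$. When $r=r'$, let $\lambda$ be exterior multiplication. We claim that
$$\begin{aligned}\phi_r\cdot\phi_{r'}&=(\phi_{r'}\cdot\phi_r)\circ\tau+b(r,r')\,\theta,\\ \phi_r\cdot\phi_r&=\phi_r\circ\lambda+q(r)\,\theta.\end{aligned}\tag{3.4}$$

By (3.3), it suffices to evaluate on the basis $1,\xi,\xi',\xi'\xi$. The two sides agree on $1$, and they vanish on $\xi$ and $\xi'$ by parity. On $\xi'\xi$ the values are as follows.

* The left sides give $0$. Up to sign, $\xi'\xi$ is obtained by inserting $\xi:Q\to M\otimes K(r)$ between the two factors of $\xi':Q\to M\otimes K(r')$ and multiplying. By associativity, the value factors through $\phi_r^\sharp(\xi)$, which has odd degree and is zero.
* By symmetry, $(\phi_{r'}\cdot\phi_r)\circ\tau$ gives $0$ on $\xi\xi'$. Hence it gives $b(r,r')$ on $\xi'\xi$.
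* The morphism $\phi_r\circ\lambda$ gives $\phi_r^\sharp(\xi_r^2)=q(r)$.
* The morphism $\theta$ gives $\iota'\iota(\xi'\xi)=-1$.

This proves (3.4).

Put $K_n=K(r_1,\dots,r_n)$ and $\phi_n=\phi_{r_1}\cdots\phi_{r_n}:K_n\to M$. Use (3.4), with the chosen lifts, to sort the factors of $\phi_n\cdot\phi_n$ and to merge repeated ones. This gives
$$\phi_n\cdot\phi_n=\phi_n\circ\nu$$
for a chain map $\nu:K_n\otimes K_n\to K_n$. Each rewriting step is a defining relation of $\widetilde{\mathcal C}$, so $\nu$ is Clifford multiplication. Thus $\phi_n$ is a map of monoids.

If the list is infinite, (3.3) shows that the towers $[K_n,M]^*$ and $[K_n\otimes K_n,M]^*$ have surjective transition maps. Their $\lim^1$ terms vanish, so the $\phi_n$ assemble to a map of monoids $\widetilde{\mathcal C}\to M$.

In either case the map is unital and $Q$-linear, and both sides have cohomology $Q/I$. It is therefore an isomorphism. ∎

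## 4. The quadratic form of a cochain algebra

We work with $E_2$-algebras in the $\infty$-category of complexes of abelian groups. The cochains $C^*(X)$ form an $E_\infty$-algebra, naturally in $X$. A polynomial ring carries the structure given by its strictly commutative product.

We use the theorem that taking module categories is a symmetric monoidal functor on $E_1$-algebras [Lu, §§4.8.5, 7.1.2]. An $E_2$-map $f:Q\to C$ therefore induces a monoidal extension-of-scalars functor. Its right adjoint is lax monoidal, and makes $C$ into a monoid $M_f$ in $D(Q)$ with cohomology ring $H^*(C)$. This construction has three formal properties.

* **(F1)** Postcomposing $f$ with an $E_2$-map gives a map of monoids. Homotopic maps $f$ give isomorphic monoids.
* **(F2)** Precomposing $f$ with a ring map $Q'\to Q$ gives restriction of scalars.
* **(F3)** The monoid of $f\otimes f':Q\otimes Q'\to C\otimes C'$ is the external tensor product of $M_f$ and $M_{f'}$.

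**Lemma 5.** *Let $X$ be a pointed even space and let $a\in H^{2m}(X)$, $m\geq1$. There is a map of augmented $E_2$-algebras $\mathbb Z[z]\to C^*(X)$ sending $z$ to $a$ in cohomology.*

*Proof.* We recall why $\mathbb Z[z]$ is built from $E_2$-cells of even degree (compare [ABM]). Give $z$ an auxiliary weight $1$. The double bar construction computes derived $E_2$-indecomposables, up to a shift by $2$ [BM]. For $\mathbb Z[z]$ its homology is a divided power algebra on one even class of weight $1$. So in each positive weight the indecomposables are a single copy of $\mathbb Z$, in even degree.

Suppose that $F\to\mathbb Z[z]$ is an equivalence in weights below $w$, and that $F$ has cells only in those weights. The decomposables in weight $w$ depend only on lower weights. Hence the cofibre in weight $w$ agrees with the cofibre on indecomposables, which is one copy of $\mathbb Z$ in even degree. Attaching one even cell makes the map an equivalence in weight $w$. Induction on $w$ gives the cell structure.

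Now forget the weights and send the first cell to $a$. The obstructions to extending over the other cells lie in odd-degree cohomology of $X$, which is zero. ∎

Let $C=C^*(X)$ with $X$ even, and put $A=H^*(X)$. For an $E_2$-map $f:Q\to C$, write $q_f$ and $b_f$ for the forms of $M_f$.

The multiplication of $C$ is an $E_\infty$-map. So two $E_2$-maps $f,f'$ have a product
$$f\star f':Q\otimes Q'\to C\otimes C\to C.$$
This product is associative, commutative and unital up to homotopy.

**Lemma 6.** *The form $b_{f\star f'}$ restricts to $b_f$ on $I\otimes1$ and to $b_{f'}$ on $1\otimes I'$. These two subgroups are orthogonal.*

*Proof.* The first statement follows from (F2). By (F3), the classes $\xi_r\otimes1$ and $1\otimes\xi_{r'}$ for $M_{f\otimes f'}$ come from different tensor factors, so they anticommute. Now apply (F1) to $C\otimes C\to C$. ∎

For an $E_2$-map $f:\mathbb Z[z]\to C$, define
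$$s(f)=q_{f\star f}(z\otimes1-1\otimes z)\in A^{2|z|-2}.$$
This class is natural in $X$.

**Proposition 7.** *Let $f:Q\to C$ be the $\star$-product of $E_2$-maps $f_z:\mathbb Z[z]\to C$, one for each variable. For $r,r'\in I$,*
$$b_f(r,r')=\sum_z s(f_z)\frac{\partial r}{\partial z}\frac{\partial r'}{\partial z},\qquad 2q_f(r)=\sum_z s(f_z)\Big(\frac{\partial r}{\partial z}\Big)^2 .$$

An infinite $\star$-product means the colimit of the finite ones.

*Proof.* By (F2) we may assume that there are finitely many variables. For $u\in Q$ put $\delta u=u\otimes1-1\otimes u$. This lies in the kernel of $Q\otimes Q\to A$. We compute $b_{f\star f}(\delta r,\delta r')$ in two ways.

By Lemma 6, it equals $2b_f(r,r')$.

On the other hand, modulo the square of the ideal generated by the $\delta z$,
$$\delta r\equiv\sum_z\Big(\frac{\partial r}{\partial z}\otimes1\Big)\delta z.$$
Moreover, $f\star f$ is the $\star$-product of the maps $f_z\star f_z$. By Lemma 6, distinct $\delta z$ are therefore orthogonal, and $b_{f\star f}(\delta z,\delta z)=2s(f_z)$. So (3.2) gives
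$$b_{f\star f}(\delta r,\delta r')=2\sum_z s(f_z)\frac{\partial r}{\partial z}\frac{\partial r'}{\partial z}.$$
Since $A$ is torsion-free, we may cancel $2$. The second formula follows from $b_f(r,r)=2q_f(r)$. ∎

Now return to the situation of Theorem A, with compatible base points. By Lemma 5, choose augmented $E_2$-maps $\mathbb Z[x]\to C^*(B)$ for the generators of $S$, and let $f_x$ be their composites to $C^*(X)$. Choose maps $f_y:\mathbb Z[y]\to C^*(X)$ for the other variables. Let $f:Q\to C^*(X)$ be the $\star$-product of all of these.

By Lemma 1, Proposition 4 applies to $M_f$. It gives a Clifford dga $\widetilde{\mathcal C}$ for any choice of lifts of $q_f$ and $b_f$.

**Proposition 8.** *There is an isomorphism of $P\otimes R$-algebras $H^*(Y;R)\cong H^*(\widetilde{\mathcal C}\otimes_SR)$, natural in $R$.*

*Proof.* The restriction of $f$ to $S$ factors through an equivalence of augmented $E_2$-algebras $S\to C^*(B)$. The null-homotopy of $Y\to B$ thus identifies the composite $S\to C^*(X)\to C^*(Y)$ with $S\to\mathbb Z\to C^*(Y)$.

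By (F1), (F2) and adjunction, we obtain a map of monoids in $D(\mathbb Z)$,
$$M_f\otimes^{\mathbb L}_S\mathbb Z\longrightarrow C^*(Y).$$
This is the Eilenberg–Moore map $C^*(X)\otimes^{\mathbb L}_{C^*(B)}\mathbb Z\to C^*(Y)$. It is a quasi-isomorphism because $B$ is simply connected and the spaces have homology of finite type [EM].

Since $\widetilde{\mathcal C}$ is semifree over $S$, Proposition 4 identifies the source with $\widetilde{\mathcal C}\otimes_S\mathbb Z$. Under this identification, each $y$ maps to its pull-back to $Y$. Finally, tensor with $R$, and use $C^*(Y)\otimes^{\mathbb L}R\simeq C^*(Y;R)$, which holds by finite type. ∎

## 5. The class $s(f)$ is a Steenrod square

**Proposition 9.** *Let $X$ be even, and let the $E_2$-map $f:\mathbb Z[z]\to C^*(X)$ send $z$ to $a\in H^{2m}(X)$. Then $s(f)\equiv Sq^{2m-2}a\pmod2$.*

*Proof.* Consider maps $f_z$ whose cohomology classes satisfy a polynomial relation $r$. By Proposition 7,
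$$\sum_z s(f_z)(\partial r/\partial z)^2\equiv0\pmod 2.$$
Taking $r=z_1-z_2$ shows that $s(f)\bmod2$ depends only on $a$. Call it $\sigma(a)$. By Lemma 5, $\sigma$ is defined on all classes of positive degree, and it is natural for maps of even spaces. Taking $r=z_3-z_1z_2$ gives
$$\sigma(aa')=a^2\sigma(a')+a'^2\sigma(a).\tag{5.1}$$

For the generator $u\in H^2(\mathbb{CP}^\infty)$ we have $\sigma(u)=\varepsilon u$, for some $\varepsilon\in\mathbb F_2$. We first show that $\sigma(a)=\varepsilon Sq^{2m-2}a$ in general.

By (5.1) and the Cartan formula, this holds for $u_1\cdots u_m\in H^{2m}((\mathbb{CP}^\infty)^m)$. The map $(\mathbb{CP}^\infty)^m\to MU(m)$ pulls the Thom class back to $u_1\cdots u_m$, and it is injective on mod $2$ cohomology. So the formula holds for the Thom class.

For general $a$, we may replace $X$ by its $(4m-2)$-skeleton in an even cell structure. Represent $a$ on the $2m$-skeleton by a map to $S^{2m}\subset MU(m)$. The obstructions to extending this map lie in the groups $\pi_j(MU(m))$ with $j$ odd and $j\le4m-3$.

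These groups are in the stable range, so they equal $\pi_{j-2m}(MU)$. They vanish by Milnor's theorem that complex cobordism is concentrated in even degrees [Mi]. Hence $a$ is pulled back from the Thom class, and the formula holds for $a$.

It remains to show that $\varepsilon=1$. Apply Proposition 8 to the map $\mathbb{CP}^\infty\to\mathbb{CP}^\infty$ with $x\mapsto2y$. Its fibre is $\mathbb{RP}^\infty$, and there is one relation, $r=x-2y$.

In $A=\mathbb Z[y]$ we have $s(f_x)=2cy$ and $s(f_y)=c'y$, for integers $c,c'$ with $c\equiv\varepsilon \pmod 2$. Proposition 7 gives $q_f(r)=(c+2c')y$. Hence
$$H^*(\mathbb{RP}^\infty;\mathbb F_2)\cong\mathbb F_2[y,e]/(e^2-\varepsilon y).$$
The degree-one generator has nonzero square, so $\varepsilon=1$. ∎

## 6. Proofs of the theorems

We must still show that only the classes $s(f_z)$ modulo $2$ matter.

Let $k$ be a commutative ring, and let $V$ be the free graded $P\otimes k$-module on the $e_i$. For a quadratic form $q$ on $V$ that doubles degrees, let $\mathrm{Cl}(q)$ be its Clifford dga, with $de_i=\bar r_i$. In the basis of ordered monomials, neither $d$ nor the contractions $\iota_\ell$ depend on $q$.

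Call a homogeneous linear form $\ell$ *negligible* if $\iota_\ell$ is $k$-linearly null-homotopic. We need two examples.

* The form $\ell_y(e_i)=\partial\bar r_i/\partial y$ is negligible. Indeed $\iota_{\ell_y}=\partial_yd-d\partial_y$, where $\partial_y$ differentiates the coefficients of ordered monomials.
* The form $\bar r_je_i^*$ is negligible, where $e_i^*$ is the coordinate form. Indeed $\bar r_j\iota_i=d\circ(e_j\iota_i)-(e_j\iota_i)\circ d$.

**Lemma 10.** *Let $q'=q+\sum_\nu\ell_\nu\ell'_\nu$, where each $\ell_\nu$ is negligible and the degrees of $\ell_\nu,\ell'_\nu$ add to zero. Assume that, for each $i$, only finitely many $\ell_\nu(e_i)$ are nonzero. Then*
$$H^*(\mathrm{Cl}(q')\otimes_kR)\cong H^*(\mathrm{Cl}(q)\otimes_kR)$$
*as $P\otimes R$-algebras, naturally in the commutative $k$-algebra $R$.*

*Proof.* First take a single term $\ell\ell'$. On $\mathrm{Cl}(q)$ put $Du=(-1)^{|u|+1}\iota_\ell u$ and $D'=\iota_{\ell'}$. Define
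$$u*v=uv+(Du)(D'v).$$
The operators $D$ and $D'$ commute and square to zero, and
$$D(uv)=(-1)^{|v|}(Du)v+u\,Dv.$$
It follows that both $(u*v)*w$ and $u*(v*w)$ equal
$$uvw+(Du)(D'v)w+u(Dv)(D'w)+(-1)^{|v|}(Du)v(D'w)+(Du)(DD'v)(D'w).$$
So $*$ is associative. Since $dD=Dd$ and $dD'=-D'd$, the differential is a derivation for $*$.

For $v\in V$ we have $v*v=q(v)+\ell(v)\ell'(v)$. The identity of $V$ therefore extends to a dga map
$$\mathrm{Cl}(q+\ell\ell')\to(\mathrm{Cl}(q),*).$$
This map is unitriangular with respect to the length of monomials, so it is an isomorphism.

Let $u,v$ be cocycles with coefficients in $R$. Then $Du$ is a coboundary and $D'v$ is a cocycle. Hence $u*v$ and $uv$ are cohomologous. This proves the lemma for one term.

In general, apply this to the terms in succession. In any bounded range of degrees, all but finitely many steps are the identity. ∎

**Proof of Theorem A.** Take $f$ as in Proposition 8. By Proposition 9, there are $u_z\in Q$ such that $s_z-2u_z$ represents $s(f_z)$. For a variable $x$ of $S$, apply Proposition 9 on $B$ and use naturality. This allows us to take $u_x\in S^+$.

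Write $\partial_z=\partial/\partial z$. By Proposition 7, the element
$$\tilde b_{ij}=\beta_{ij}-2\sum_zu_z\,\partial_zr_i\,\partial_zr_j$$
lifts $b_f(r_i,r_j)$. Since $b_f(r_i,r_i)=2q_f(r_i)$, the class of $\beta_{ii}$ is divisible by $2$ in $A$, as claimed in the construction. Since $A$ is torsion-free, the element
$$\tilde q_i=\gamma_i-\sum_zu_z(\partial_zr_i)^2$$
lifts $q_f(r_i)$.

Form $\widetilde{\mathcal C}$ with these lifts. Because $\bar u_x=0$, the quadratic forms of $\mathcal C$ and $\widetilde{\mathcal C}\otimes_S\mathbb Z$ differ by $\sum_y\ell_y\cdot(\bar u_y\ell_y)$. Proposition 8 and Lemma 10 now prove (1).

As a complex of $P\otimes R$-modules, $\mathcal C\otimes R$ is $K(\mathbf r)\otimes_SR$. By Lemma 1, $K(\mathbf r)$ is an $S$-free resolution of $A$. This proves (2).

Suppose that $2$ is invertible in $R$, and take $k=R$. Then
$$\bar\gamma_i=\tfrac12\bar\beta_{ii}+\sum_jp_{ij}\bar r_j$$
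for some $p_{ij}\in P\otimes R$. Since $\bar s_x=0$, the quadratic form of $\mathcal C\otimes R$ is
$$\sum_y\ell_y\cdot\big(\tfrac12\bar s_y\ell_y\big)+\sum_{i,j}(\bar r_je_i^*)(p_{ij}e_i^*).$$
By Lemma 10 we may replace it by zero. The resulting dga is the Koszul algebra $K(\mathbf r)\otimes_SR$, which computes $\operatorname{Tor}^S(A,R)$ with its usual product. This proves (3). ∎

**Proof of Theorem B.** The Bruhat decomposition shows that $G/T$ is even. By Proposition 3, Theorem A applies. It gives everything except degeneration.

For $R=\mathbb Z/n$, the groups $E_3(G;R)$ and $H^*(G;R)$ have the same finite order in each total degree. So all differentials $d_j$ with $j\ge3$ vanish.

Over $\mathbb Z$, suppose inductively that $E_j=E_3$. Any value of $d_j$ maps to zero in $E_3(G;\mathbb Z/n)$ for every $n$. By the universal coefficient theorem for the free complex $E_2$, it is divisible by every $n$. It lies in a finitely generated group, so it is zero.

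Degeneration follows for every finitely generated coefficient group. Every element of $E_3(G;R)$ comes from such a subgroup of $R$, so naturality gives the general case. ∎

**Proof of Theorem C.** By Borel's theorem, $H^*(BL)$ is a polynomial ring. The space $X=EL\times_L(G/T)$ fibres over $BL$ with fibre $G/T$. Hence $X$ is even, and $H^*(X)$ is free over $H^*(BL)$ with quotient $H^*(G/T)$.

By Proposition 3 and Lemma 2, $H^*(X)$ is a complete intersection. The principal $T$-bundle $EL\times_LG\to X$ is classified by a map $X\to BT$. Its homotopy fibre is $EL\times_LG\simeq L\backslash G\cong G/L$. ∎

## 7. Examples

### The group $G_2$

This is a check against [DZ]. The classical presentation is
$$H^*(G_2/T)=\mathbb Z[t_1,t_2,y]/(t_1^2+t_1t_2+t_2^2,\ \ 2y-t_1^3,\ \ y^2).$$
So $de_1=0$, $de_2=2y$ and $de_3=y^2$. In $H^*(G_2/T)$,
$$\beta_{11}=t_1(2t_1+t_2)^2+t_2(t_1+2t_2)^2=6y.$$
Thus $e_1^2=3y$, which is cohomologous to $y$. This is the relation $\varrho_3^2=x_6$ of [DZ, Theorem 1.4].

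### All semisimple groups of type A

Let $G=(SU(n_1)\times\dots\times SU(n_k))/Z$, where $Z$ is any central subgroup. Regard $Z$ as a subgroup of the torus of scalars $D=U(1)^k$, and write $H^*(BD)=\mathbb Z[y_1,\dots,y_k]$.

Let $\rho_\alpha$ run through the following polynomials:

* the linear forms given by a basis of the characters of $D$ that are trivial on $Z$;
* the monomials $\binom{n_j}{i}y_j^i$, for $1\le j\le k$ and $2\le i\le n_j$.

Put $|\rho_\alpha|=2d_\alpha$, and define integers $a_{\alpha j}$ by $\partial\rho_\alpha/\partial y_j=a_{\alpha j}y_j^{d_\alpha-1}$.

**Corollary.** *The ring $H^*(G;R)$ is the cohomology of the $R[y_1,\dots,y_k]$-algebra with generators $e_\alpha$, differential $de_\alpha=\rho_\alpha$, and relations*
$$e_\alpha^2=\sum_j\binom{a_{\alpha j}}2y_j^{2d_\alpha-1},\qquad e_\alpha e_\beta+e_\beta e_\alpha=\sum_ja_{\alpha j}a_{\beta j}\,y_j^{d_\alpha+d_\beta-1}\quad(\alpha\ne\beta).$$

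*Proof.* Let $\widetilde G=(\prod_j SU(n_j)\times D)/Z$, with $Z$ embedded antidiagonally. Then $G$ is the fibre of $BD\to B\widetilde G$. Let $V_j$ be the representation $(g,t)\mapsto t_jg_j$ of $\widetilde G$.

Apply Leray–Hirsch to $B\widetilde G\to B(D/Z)$. It shows that $H^*(B\widetilde G)$ is polynomial on the chosen characters and the Chern classes $c_i(V_j)$, $2\le i\le n_j$. These generators $x_\alpha$ restrict to the $\rho_\alpha$.

Take $r_\alpha=\rho_\alpha-x_\alpha$ and $s_{y_j}=y_j$. For a character take $s_x=-x$. For $c_i(V_j)$ take minus the monomial symmetric function of type $(2^{i-1},1)$ in the Chern roots. In both cases $s_{x_\alpha}$ restricts to $-\sum_ja_{\alpha j}y_j^{2d_\alpha-1}$. Theorem A now gives the stated relations. ∎

For example, when $G=SU(n)/(\mathbb Z/m)$, the generator of degree one satisfies $de=my$ and $e^2=\binom m2y$. For $m=4$, this square is zero with $\mathbb F_2$ coefficients and nonzero with $\mathbb Z/4$ coefficients.
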